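\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\def\CP{\mathbf{CP}^{2}}
\def\CPb{\overline{\mathbf{CP}}^{\,2}}
\def\RP{\mathbf{RP}^{2}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\CM{\mathcal{M}}
\def\CG{\mathcal{G}}
\def\CR{\mathcal{R}}
\def\qi{\mathbf{i}}
\def\qj{\mathbf{j}}
\def\g{\gamma}
\def\de{\delta}
\def\ve{\varepsilon}
\def\bd{\partial}
\def\x{\times}

\begin{document}

\title{Singular Instantons and Irreducible Exotic Klein Bottles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Instantons with a singularity along an embedded surface were introduced by Kronheimer and Mrowka in 1993 \cite{KM1}, and they have been a rich source of genus bounds ever since. They have been of no use for telling two homotopic closed surfaces apart. Indeed, Kronheimer \cite{K1} showed that the invariants of \cite{KM1} depend only on the homotopy class of the surface. In this paper we show that homotopy invariance fails for the more general singular bundles of \cite{KM2}. We use the resulting invariant to settle a question about nonorientable surfaces in $S^4$.

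Let $F\subset S^4$ be a closed connected smooth surface. Put $h=2-\chi(F)$, and let $e$ be the normal Euler number. When $F$ is nonorientable we call $h$ its genus. The Whitney--Massey inequality \cite{Ma} says that $|e|\le 2h$. Let $P$ be the standard projective plane with $e=2$; its double branched cover is $\CPb$. Write $U_h$ for the connected sum of $h$ copies of $P$. A surface is \emph{unknotted} if it is a connected sum of standard tori, copies of $P$, and copies of the mirror image of $P$. It is \emph{reducible} if it is smoothly a connected sum $F'\#U$, where $U$ is unknotted and is not a sphere. It is \emph{exotic} if it is topologically, but not smoothly, unknotted.

Kinoshita asked whether every projective plane in $S^4$ is reducible (see \cite{KS}). In higher genus there are irreducible surfaces \cite{Liv,LP}, but the obstructions used there are topological. They leave open the purely smooth form of the question: in which genera can a topologically unknotted surface be irreducible? The exotic surfaces of Finashin, Kreck and Viro \cite{FKV}, of Finashin \cite{Fi}, and of Mati\'c, \"Ozt\"urk, Reyes, Stipsicz and Urz\'ua \cite{MORSU} have genus $10$, $6$ and $5$. They are detected by exotic smooth structures on their double branched covers, and such a surface is irreducible when its cover has no standard summand. For a Klein bottle, this method would require an exotic simply connected $4$-manifold with $b_2=2$. Miyazawa \cite{Mi} has used real Seiberg--Witten theory to find exotic projective planes, and hence exotic surfaces of every genus. All of these are connected sums of an unknotted surface with a $2$-knot, so they are reducible. We prove the following.

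\begin{thm}\label{main}
For each $h\ge2$ there are smooth surfaces $F_{h,d}\subset S^4$, $d=3,5,7,\dots$, with these properties.
\begin{enumerate}
\item $F_{h,d}$ is topologically isotopic to $U_h$.
\item $F_{h,d}$ is irreducible.
\item For each $k\ge0$, the pairs $(S^4,F_{h,d}\#U_k)$ are mutually nondiffeomorphic, and none is diffeomorphic to $(S^4,U_{h+k})$.
\item The double branched cover of $F_{h,d}$ is diffeomorphic to $\#h\CPb$.
\end{enumerate}
\end{thm}

As far as we know, these are the first irreducible exotic Klein bottles in $S^4$. They also appear to be the first irreducible exotic surfaces of any genus with extremal Euler number, or with a standard double branched cover. Mirror images give the same result for $e=-2h$. Our method says nothing about projective planes, or about surfaces with $|e|<2h$.

The invariant which proves this is a nonnegative integer $q(F,\de)$. It is defined when $F$ is nonorientable, $e=2h$, and the double branched cover is simply connected, and it depends on a nonzero class $\de\in H^1(F;\Z_2)$. It counts the anti-self-dual connections of smallest possible energy on the orbifold with cone angle $\pi$ along $F$. Along $F$ such a connection determines a real line bundle, the axis of its holonomy around a meridian. We require this line bundle to have first Stiefel--Whitney class $\de$. In \cite{KM1} it is always trivial.

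Let $\g$ be a two-sided simple closed curve on $F$. Suppose that $\pi_1(S^4\setminus F)=\Z_2$, and let $F_K$ be obtained by twisted rim surgery along $\g$ with the $(2,d)$ torus knot $K$. Our formula is that
\[ q(F_K,\de)=\begin{cases} d\cdot q(F,\de) & \text{if }\de(\g)=1,\\ q(F,\de) & \text{if }\de(\g)=0,\end{cases} \]
for every $\de$ with $\de^2\ne0$. In particular, the Klein bottle $F_{2,3}$ is obtained from $U_2$ by a single twisted rim surgery with a trefoil.

Irreducibility comes from a simple relation: if $F=P\#F'$ and $\de$ is the class carried by $P$, then $q(F,\de)=1$, no matter how $F'$ is knotted. This is an equivariant counterpart of the lowest order blowup relations for Donaldson invariants; see Fintushel and Stern \cite[\S2]{FS1}. As there, it is proved by stretching a neck and using the fact that $\CPb$ has a single instanton of least energy.

Rim surgery is due to Fintushel and Stern \cite{FS2}, and its twisted version to Kim \cite{Kim} and Kim and Ruberman \cite{KR}. Computing the effect of a knot surgery by counting flat connections is an idea of Kronheimer \cite{K2}. Instantons invariant under an involution were studied by Wang \cite{W}.

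\section{An instanton count for nonorientable surfaces}

Call a connected nonorientable surface $F\subset S^4$ \emph{admissible} if $e=2h$ and the double branched cover $Y$ is simply connected. Then $b_2(Y)=h$ and $Y$ has signature $-e/2=-h$, so $Y$ is negative definite. Let $\tau$ be the covering involution. We regard $(S^4,F)$ as the orbifold $Y/\tau$, whose orbifold fundamental group is $\Z_2$.

By a \emph{bundle} we mean an oriented Euclidean $3$-plane orbifold bundle $E$ on which the isotropy groups along $F$ act nontrivially. Over $(S^4,F)$ this is the same as a $\tau$-equivariant bundle on $Y$ on which $\tau$ acts, in the fibers over $F$, by rotation through $\pi$. The axes of these rotations form a real line bundle over $F$. Let $\de(E)\in H^1(F;\Z_2)$ be its first Stiefel--Whitney class.

The \emph{charge} of a connection $A$, over the orbifold or a piece of it, is $-2\int p_1(A)$. For an anti-self-dual connection it is a positive constant times the Yang--Mills energy. Over the closed orbifold it is the integer $k=-\langle p_1(E),[Y]\rangle$.

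We use the determinant one gauge group $\CG$, which consists of the sections of the bundle of groups $SU(2)$ associated to $E$. Let $\CM(E)$ be the space of anti-self-dual connections on $E$ modulo $\CG$. We need the following facts from \cite[\S2]{KM2}. The determinant line of the deformation operator is orientable over the space of irreducible connections modulo $\CG$. The formal dimension of $\CM(E)$ is
\[ k-3+\tfrac12e+\chi(F)=k-1. \]
A bubble carries off charge at least $4$, as one sees by working on $Y$.

\begin{lem}\label{irred}
Let $F$ be admissible, and suppose that $\de(E)\ne0$.
\begin{enumerate}
\item Let $W$ be a connected $4$-dimensional suborbifold such that $\de(E)$ is nonzero on $F\cap W$. Then every connection on $E|_W$ is irreducible; that is, its stabilizer in $\CG$ is $\{\pm1\}$.
\item There is no flat connection on $E$.
\end{enumerate}
\end{lem}

\begin{proof}
A larger stabilizer gives a nonzero parallel section of $E|_W$. Along $F$ this section is fixed by the isotropy groups, so it trivializes the bundle of axes. This proves (1). A flat connection on $E$ has holonomy group of order at most $2$, and so has a nonzero parallel section. This proves (2).
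\end{proof}

Now let $E$ have charge $1$ and $\de(E)\ne0$. There is too little energy for bubbling, and there are no reducible connections. Thus $\CM(E)$ is the compact zero set of an orientable Fredholm section of index $0$. After a small holonomy perturbation \cite{D1,KM2} it is a finite set of regular points. Let $n(E)$ be their signed count. Compactness and irreducibility persist along any path of metrics and small perturbations, so $|n(E)|$ is independent of these choices. Define
\[ q(F,\de)=\sum_E|n(E)|, \]
where the sum is over the isomorphism classes of bundles of charge $1$ with $\de(E)=\de$. By Uhlenbeck's compactness theorem, only finitely many of the moduli spaces are nonempty. The function $q(F,\cdot)$ is an invariant of the smooth pair $(S^4,F)$. (A diffeomorphism between admissible pairs preserves the orientation of $S^4$, because $e>0$.)

We shall compute $q$ by stretching necks. The next lemma says where the energy goes. Here and below, pieces with boundary are given cylindrical ends.

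\begin{lem}\label{energy}
Let $F$ be admissible and write $(S^4,F)=W\cup_\Sigma Z$. Let $E$ be a bundle over $W$ with $\de(E)\ne0$. Suppose that every flat connection on $E|_\Sigma$ extends to a flat connection on some bundle over $Z$. Then the charge of any finite energy anti-self-dual connection on $E$ is a positive integer.
\end{lem}

\begin{proof}
The connection is asymptotic to a flat connection on $\Sigma$. Cut it off, and extend it by a flat connection over $Z$. This gives a connection of the same charge over $(S^4,F)$, so the charge is an integer. If the charge were zero, we would get a flat connection on a bundle with $\de\ne0$, contrary to Lemma~\ref{irred}.
\end{proof}

Suppose that such a $W$ is contained in a closed orbifold, and that we stretch the neck along $\Sigma$. By the lemma, a sequence of solutions of charge $1$ has a subsequence which converges to a solution of charge $1$ on $W$ and to a flat connection elsewhere. By compactness, the same holds for a sufficiently small perturbation supported in a compact part of $W$. The charge $1$ moduli spaces of $W$ are compact for the same reason.

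We use the standard gluing theorem in the following form. See \cite[\S7.2]{DK}, \cite{D2} and \cite{MMR}, and \cite{KM2} for the orbifold setting.

\begin{thm}\label{glue}
Let $E$ be a bundle over a closed orbifold $W\cup_\Sigma Z$, and fix a perturbation supported in $W$. Let $\CR$ be the space of flat connections on $E|_\Sigma$ modulo $\CG$. Assume that $\CR$ is a manifold with tangent spaces $H^1(\Sigma;\alpha)$, and that its stabilizers have constant dimension. Let $\mathcal S$ be the set of pairs $(A_W,A_Z)$, consisting of a solution on $W$ and a flat connection on $Z$, which have the same limit in $\CR$ and fit together to give the bundle $E$. Assume that:
\begin{enumerate}
\item as the neck length tends to infinity, every sequence of solutions has a subsequence converging, with no loss of charge, to a pair in $\mathcal S$;
\item $\mathcal S$ is finite, and each $A_W$ which occurs is irreducible, regular and isolated, its limit being allowed to vary in $\CR$;
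\item for each $A_Z$ which occurs, the restriction $H^i(Z;A_Z)\to H^i(\Sigma;A_Z)$ is an isomorphism for $i=0,1$, and the intersection form on $H^2(Z,\Sigma;A_Z)$ has no positive direction.
\end{enumerate}
Then for a long neck $\CM(E)$ is regular and is in bijection with $\mathcal S$. The bijection is natural for isomorphisms of bundles. Up to an overall sign, the sign of a solution is the product of the sign of $A_W$ with the local degree at $A_Z$ of the boundary map from the oriented moduli space of $Z$ to $\CR$.
\end{thm}

\section{Some relations for connected sums}

We begin with the standard projective plane. Here $Y=\CPb$, and $\tau$ is complex conjugation.

\begin{lem}\label{plane}
For the Fubini--Study metric there is, up to isomorphism, exactly one pair $(E,A)$ consisting of a bundle of charge $1$ over $(S^4,P)$ and an anti-self-dual connection on it. It has $\de(E)\neq0$ and is regular. Its automorphism group is generated by an involution which does not lift to $\CG$.
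\end{lem}

\begin{proof}
Lift $A$ to $\CPb$. The metric is anti-self-dual and has positive scalar curvature, so $H^2_A=0$ by \cite{AHS}. The index formula on $\CPb$ gives
\[ \dim H^1_A-\dim H^0_A=2-3=-1. \]
Since $A$ is not flat, $\dim H^0_A\le1$. Hence $H^1_A=0$, and $A$ is the anti-self-dual connection on $\R\oplus L$, where $c_1(L)^2=-1$. We may take $L$ to be the tautological line bundle.

A lift of $\tau$ which preserves $A$ acts on the summand $\R$ by $\pm1$. Since $\tau^*L\not\cong L$, it acts by $-1$ on $\R$ and antilinearly on $L$. Complex conjugation is such a lift. Any other differs from it by a constant $e^{i\theta}$, and is therefore conjugate to it by $e^{i\theta/2}$. The bundle of axes is the real tautological line bundle over $\RP$, so $\de(E)\ne0$. The deformation complex on the orbifold is the invariant part of the one on $\CPb$, so $A$ is regular.

The only nontrivial constant rotation of $L$ which commutes with conjugation is $-1$. Its two lifts to $SU(2)$ are the unit vectors $\pm u$ of the summand $\R$, viewed as imaginary quaternions. These are exchanged by $\tau$, so neither descends to the orbifold.
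\end{proof}

Consider a connected sum $F=F_1\#F_2$ of admissible surfaces. It is admissible, and each class in $H^1(F;\Z_2)$ has the form $\de_1+\de_2$ with $\de_i\in H^1(F_i;\Z_2)$.

\begin{thm}\label{sum}
Let $F_1$ and $F_2$ be admissible.
\begin{enumerate}
\item If $\de_1\ne0$ and $\de_2\ne0$, then $q(F_1\#F_2,\de_1+\de_2)=0$.
\item If $\de_P$ is the nonzero class on $P$, then $q(P\#F_2,\de_P)=1$.
\end{enumerate}
\end{thm}

\begin{proof}
Stretch the neck along $\Sigma=(S^3,S^1)$. This orbifold has a single flat connection. It has holonomy group $\Z_2$ and $H^1=0$, and it extends over either side. In case (1), Lemma~\ref{energy} shows that a limit of solutions has charge at least $1$ on each side. So for a long neck there are no solutions of charge $1$.

In case (2), let $W$ be the side containing $P$, and let $Z$ be the other side. Use a metric on $(S^4,P)$ which is flat near the gluing point and so close to the Fubini--Study metric that the conclusions of Lemma~\ref{plane} still hold. By Lemma~\ref{energy}, a limit of solutions has charge $1$ on $W$ and is flat on $Z$. Removing the singularity, we see that $A_W$ is the connection of Lemma~\ref{plane}.

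The orbifold fundamental group of $Z$ is $\Z_2$, so $A_Z$ is also unique. Its cohomology is the sum of $H^*(B^4;\R)$ and two copies of the anti-invariant cohomology of the punctured double branched cover of $F_2$. That cover is simply connected and negative definite, so condition (3) of Theorem~\ref{glue} holds.

The ways of identifying the two connections over $\Sigma$ form a copy of $O(2)$, and every one of these automorphisms extends to an automorphism of $A_Z$. Hence, for a long neck, there is exactly one isomorphism class of pairs $(E,A)$ of charge $1$ with $\de(E)=\de_P$, and it is regular. The automorphism of $A_W$ extends to an automorphism $g$ of $A$. It does not lift to $\CG$, since it does not lift over $W$.

The obstruction to lifting an automorphism of $E$ to $\CG$ lies in $H^1(S^4\setminus F;\Z_2)=\Z_2$. Thus $g$ and the image of $\CG$ generate all automorphisms of $E$. The isomorphism class of $A$ is therefore a single $\CG$-orbit, and $|n(E)|=1$.
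\end{proof}

Let $c_1,\dots,c_h\in H_1(U_h;\Z_2)$ be the classes of the cores of the $h$ crosscaps, and let $c_1^*,\dots,c_h^*$ be the dual basis. Note that $(c_i^*)^2\ne0$. Applying Theorem~\ref{sum} to each of the summands of $U_h$ in turn, we obtain:

\begin{cor}\label{unknot}
For $h\ge2$ we have $q(U_h,c_i^*)=1$ for each $i$, and $q(U_h,\de)=0$ for every other nonzero $\de$. \qed
\end{cor}

The same theorem gives our obstruction to reducibility.

\begin{cor}\label{red}
Let $F$ be admissible, with $h\ge2$. If $F$ is reducible, then $q(F,\de)=1$ for some $\de$ with $\de^2\ne0$.
\end{cor}

\begin{proof}
Let $F=F'\#U$, where $U$ is unknotted and is not a sphere. The quantity $2h-e$ is additive under connected sum, and it is nonnegative by the Whitney--Massey inequality. So it vanishes on every summand of $F$. It is positive for the torus and for the mirror image of $P$. Hence $U$ is a sum of copies of $P$, and $F=P\#F_2$ for some $F_2$.

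The Euler number of $F_2$ is $2(h-1)\ne0$, so $F_2$ is nonorientable. Its double branched cover is a connected summand of that of $F$, so it is simply connected. Thus $F_2$ is admissible, and Theorem~\ref{sum}(2) applies.
\end{proof}

\section{The rim surgery formula}

In this section $F$ is a nonorientable surface with $e=2h$ and $\pi_1(S^4\setminus F)=\Z_2$. Such a surface is admissible. Let $\g\subset F$ be a nonseparating two-sided simple closed curve. It has a neighborhood of the form
\[ N=S^1\x(B^3,I), \]
where $I$ is a diameter of the ball. Let $\mu$ be a meridian of $I$, and let $s=S^1\x\{pt\}$, where the point lies in $\bd B^3\setminus I$. Changing the product structure by a full rotation about $I$ replaces $s$ by $s\mu$. We may therefore choose it so that
\begin{equation}\label{twist}
s=\mu\quad\text{in }\pi_1(S^4\setminus F).
\end{equation}

Let $K$ be the $(2,d)$ torus knot, where $d=2m+1>0$. Write $X_K$ for its exterior and $\pi_K$ for its group. Let $I_K\subset B^3$ be the arc obtained by tying $K$ into $I$. Replacing $N$ by $N_K=S^1\x(B^3,I_K)$ gives a new surface $F_K\subset S^4$. It has the same genus and Euler number as $F$, and we identify the two as abstract surfaces.

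\begin{lem}\label{top}
We have $\pi_1(S^4\setminus F_K)=\Z_2$. The double branched covers of $F$ and $F_K$ are diffeomorphic.
\end{lem}

\begin{proof}
The space $N\setminus F$ deformation retracts onto $\bd N\setminus F$. So the complement of $F\cup N$ has fundamental group $\Z_2$. By van Kampen's theorem and \eqref{twist}, the group of $F_K$ is the quotient of $\langle s\rangle\x\pi_K$ by the relations $\mu^2=1$ and $s=\mu$. The second relation makes $\mu$ central. Since $\pi_K$ is generated by conjugates of $\mu$, the quotient is $\Z_2$.

The cover $Y$ of $F$ is simply connected, so removing the preimage of $N$ leaves $Y\#(S^2\x D^2)$. By \eqref{twist}, the preimage of $N_K$ is the mapping torus of the covering involution on the punctured double branched cover of $K$. By Zeeman's theorem \cite{Z}, this is the exterior of the $2$-twist spin of $K$. Its union with $S^2\x D^2$ is therefore either $S^4$ or the Gluck twist of $S^4$ along this $2$-knot. Gordon \cite{G} has shown that the Gluck twist along a twist-spun knot is again $S^4$. So the cover of $F_K$ is $Y\#S^4$.
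\end{proof}

We next compare the bundles over the two orbifolds. Let $R=S^1\x\mu\subset N$ be the rim torus, and let $Z=T^2\x D^2$ be a tubular neighborhood of it which misses $F$. As in \cite{FS2}, the pair $(S^4,F_K)$ is obtained from $(S^4,F)$ by replacing $Z$ with $Z_K=S^1\x X_K$. The meridian of $K$ is identified with $\mu$, and its longitude $\lambda$ with $\bd D^2$.

There is a degree one map $f\colon Z_K\to Z$ which is the identity on the boundary and is an isomorphism on integral homology. Extend it by the identity to a map of orbifolds. Since $BSO(3)$ is simply connected, $f$ induces a weak equivalence
\[ \operatorname{Map}(Z,BSO(3))\to\operatorname{Map}(Z_K,BSO(3)), \]
and this commutes with restriction to the boundary. Hence $E\mapsto E_K=f^*E$ is a bijection on isomorphism classes of bundles. It preserves the charge and the class $\de$.

Let $s^*$ and $\ve$ be the mod $2$ cohomology classes dual to $s$ and $\mu$. In the orbifold chart over $N$, the bundle $E$ is pulled back from its restriction to $\g$. So on $N\setminus F$, which is homotopy equivalent to $R$, it is a sum of three real line bundles, with Stiefel--Whitney classes
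\[ \de(\g)s^*,\qquad \de(\g)s^*+\ve,\qquad \ve. \]
Therefore
\begin{equation}\label{w2}
w_2(E)|_R=\de(\g)\,s^*\ve.
\end{equation}
The same formula gives $w_2(E_K)$ on $Z_K$, and on $N_K\setminus F_K$.

\begin{lem}\label{flat}
Modulo $\CG$, the bundle over $Z_K$ with $w_2=s^*\ve$ has exactly $d$ flat connections. They have vanishing cohomology in all degrees, they have the same restriction $\alpha$ to the boundary, and they all have the same sign.
\end{lem}

\begin{proof}
Flat connections modulo $\CG$ correspond to conjugacy classes of pairs $(S,\rho)$, where $S\in SU(2)$, $\rho\colon\pi_K\to SU(2)$ is a homomorphism, and
\[ S\rho(g)S^{-1}=(-1)^{\ve(g)}\rho(g)\qquad\text{for all }g\in\pi_K. \]
The group $\pi_K$ is generated by two meridians $x=\mu$ and $y$, with the relation $(xy)^mx=(yx)^my$. The element $S$ anticommutes with $\rho(x)$ and $\rho(y)$. So each conjugacy class has a unique representative with
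\[ S=\qi,\qquad\rho(x)=\qj,\qquad\rho(y)=e^{\qi\theta}\qj. \]
The relation becomes $e^{\qi d\theta}=1$, which has $d$ solutions. The longitude is $(xy)^dx^{-2d}$, up to inversion, and it is sent to $1$. Thus each solution restricts to the boundary as
\[ \alpha\colon(s,\mu,\lambda)\mapsto(\qi,\qj,1). \]

The adjoint local system splits as $\R\qi\oplus V$. The central element $s$ acts on $V$ by $-1$, so $H^*(Z_K;V)=0$. The summand $\R\qi$ is pulled back from the local system on $X_K$ defined by $\ve$. This has no cohomology, because the Alexander polynomial of $K$ does not vanish at $-1$.

To compare signs, close up $Z_K$ by attaching $T^2\x D^2$ along $\lambda$. The case $d=1$ of the calculation above shows that $T^2\x D^2$ has one flat connection, that it has no cohomology, and that its limit is $\alpha$. The closed manifold is $Q=S^1\x S^3_0(K)$, where $S^3_0(K)$ denotes $0$-surgery. By Theorem~\ref{glue}, the charge $0$ moduli space of $Q$ consists of $d$ regular points, with the same relative signs as the flat connections on $Z_K$.

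Since $K$ is a torus knot, $S^3_0(K)$ is the mapping torus of a periodic diffeomorphism of a closed surface $C$. So $Q$ is the quotient of $T^2\x C$ by a finite cyclic group, which acts on $T^2$ by translations. It is therefore a K\"ahler surface, and this is true for either orientation, since we may conjugate the complex structure of $T^2$.

On a K\"ahler surface, the deformation operator $d_A^*\oplus d_A^+$ of any connection is identified with the complex linear operator $\bar\bd_A^{\,*}\oplus\bar\bd_A$. This orients the determinant line in such a way that every regular isolated solution counts positively \cite{D1}. So the $d$ signs agree.
\end{proof}

\begin{prop}\label{odd}
If $E$ has charge $1$ and $\de(E)(\g)=1$, then $|n(E_K)|=d\,|n(E)|$.
\end{prop}

\begin{proof}
Let $W$ be the complement of $Z$ in $(S^4,F)$. It is also the complement of $Z_K$ in $(S^4,F_K)$. Stretch the neck along $\Sigma=T^3$.

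By \eqref{w2}, the space $\CR$ consists of the two points $(\qi,\qj,\pm1)$. They are irreducible and have no cohomology. They define the same $SO(3)$ connection, and it extends over $Z$. So Lemma~\ref{energy} applies to $W$. In both closed orbifolds, a limit of solutions consists of a solution of charge $1$ on $W$ and a flat connection on the other side. By Lemma~\ref{flat}, the common limit is $\alpha$.

Choose a small perturbation in $W$ for which the moduli space $\CM_W$ of charge $1$ solutions on $E|_W$ with limit $\alpha$ is regular. It is compact, and it has dimension $0$ by additivity of the index. The components of the gauge group $\CG$ of $T^3$ are detected by the charge. So each point of $\CM_W$ fits together with the flat connection on $Z$ to give $E$, and with each flat connection on $Z_K$ to give $E_K$.

Let $n_W$ be the signed count of $\CM_W$. Theorem~\ref{glue} and Lemma~\ref{flat} give $|n(E)|=|n_W|$ and $|n(E_K)|=d\,|n_W|$.
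\end{proof}

When $\de(\g)=0$ we use a different neck.

\begin{prop}\label{even}
If $E$ has charge $1$, $\de(E)(\g)=0$ and $\de(E)^2\ne0$, then $|n(E_K)|=|n(E)|$.
\end{prop}

\begin{proof}
Let $W$ be the common complement of $N$ and $N_K$. Its boundary is
\[ \Sigma=S^1\x(S^2,\text{two points}). \]
The only nonzero class on $F$ which vanishes on $F\setminus\g$ is the Poincar\'e dual of $\g$. Its square is zero, since $\g$ is two-sided. Thus $\de(E)$ is nonzero on $F\cap W$.

By \eqref{w2}, the flat connections on $E|_\Sigma$ are given by commuting pairs in $SU(2)$ in which $\mu$ has trace zero. Hence $\CR$ is the circle
\[ (s,\mu)\mapsto(e^{\qi\varphi},\qi),\qquad\varphi\in\R/2\pi\Z, \]
and every stabilizer is $U(1)$. Each point of $\CR$ extends uniquely to an abelian flat connection over $N_K$, and likewise over $N$. In particular, Lemma~\ref{energy} applies to $W$. If $e^{\qi\varphi}\ne\pm1$, there is no other flat extension over $N_K$, because $s$ is central and the centralizer of $e^{\qi\varphi}$ is abelian.

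For these abelian connections the adjoint local system is $\R\oplus V$, where $\mu$ acts on $V$ by $-1$. The double branched covers of $(S^2,\text{two points})$ and of $(B^3,I_K)$ are a $2$-sphere and a rational homology ball. Neither has any anti-invariant real cohomology. So $V$ has no cohomology on $\Sigma$ or on $N_K$. The cohomology of the adjoint system is therefore $H^*(S^1\x S^2;\R)$ on $\Sigma$, and $H^*(S^1\x B^3;\R)$ on $N_K$. This verifies the hypothesis on $\CR$ in Theorem~\ref{glue}, as well as condition (3). It also shows that the abelian connections on $N_K$ form a circle of regular solutions which maps diffeomorphically onto $\CR$. The local degree of this map is constant.

Let $\CM_W$ be the moduli space of charge $1$ solutions on $W$ whose flat extension over $N$ gives the bundle $E$. The map $f$ identifies the abelian flat connections on $N$ with those on $N_K$. So these are also the solutions whose abelian flat extension over $N_K$ gives $E_K$. For a small generic perturbation, $\CM_W$ is a finite set of regular points, and its boundary map is transverse to the two points $e^{\qi\varphi}=\pm1$ of $\CR$. It therefore misses them.

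Theorem~\ref{glue} now identifies both $\CM(E)$ and $\CM(E_K)$ with $\CM_W$. In each case the identification preserves signs, up to an overall sign.
\end{proof}

Summing the last two propositions over all bundles, we arrive at the formula.

\begin{thm}\label{formula}
Let $F\subset S^4$ be nonorientable, with $e=2h$ and $\pi_1(S^4\setminus F)=\Z_2$. Let $F_K$ be obtained by twisted rim surgery along $\g$ with the $(2,d)$ torus knot. If $\de^2\ne0$, then
\[ q(F_K,\de)=d^{\,\de(\g)}\,q(F,\de), \]
where $\de(\g)$ is regarded as the integer $0$ or $1$. \qed
\end{thm}

\section{The rim surgery formula for unknotted surfaces}

We now apply the formula to $U_h$. For $i\neq j$, the class $c_i+c_j$ is represented by a nonseparating two-sided simple closed curve which runs once through each of the two crosscaps. By Lemma~\ref{top}, twisted rim surgeries may be performed one after another.

Fix an odd integer $d\ge3$, and use the $(2,d)$ torus knot in every surgery. Let $F_{2,d}$ be obtained from $U_2$ by surgery along a curve in the class $c_1+c_2$. Let $F_{3,d}$ be obtained from $U_3$ by surgery along a curve in the class $c_1+c_2$, followed by surgery along a curve in the class $c_2+c_3$. For $h\ge4$, put
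\[ F_{h,d}=F_{2,d}\#F_{h-2,d}. \]
We form the connected sums away from the surgeries. Then $F_{h,d}\#U_k$ is obtained from $U_{h+k}$ by a sequence of twisted rim surgeries. Each of $c_1^*,\dots,c_h^*$ is nonzero on one or two of the surgery curves, and the remaining $c_i^*$ vanish on all of them. Corollary~\ref{unknot} and Theorem~\ref{formula} give the following values.

\begin{prop}\label{values}
Let $h\ge2$ and $k\ge0$, and suppose that $\de^2\ne0$. Then
\[ q(F_{h,d}\#U_k,\de)=\begin{cases} d\ \text{or}\ d^2 & \text{if }\de=c_i^*\text{ with }i\le h,\\ 1 & \text{if }\de=c_i^*\text{ with }i>h,\\ 0 & \text{otherwise.}\end{cases} \]
The value at $c_1^*$ is $d$. \qed
\end{prop}

For the topological statement we use a theorem of Conway, Orson and Powell \cite{COP}. It says that a locally flat nonorientable surface in $S^4$ of genus at most $3$, whose complement has fundamental group $\Z_2$, is topologically isotopic to the unknotted surface with the same genus and Euler number.

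\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{top}, the complements of $F_{2,d}$ and $F_{3,d}$ have fundamental group $\Z_2$. So these two surfaces are topologically unknotted, and hence so are their connected sums. This proves (1).

By Proposition~\ref{values} with $k=0$, there is no class $\de$ with $\de^2\ne0$ and $q(F_{h,d},\de)=1$. So (2) follows from Corollary~\ref{red}.

Consider the values of $q(F_{h,d}\#U_k,\cdot)$ on the classes of nonzero square. The smallest value greater than $1$ is $d$. For $U_{h+k}$ there is no value greater than $1$. This proves (3).

Finally, the double branched cover of $U_h$ is $\#h\CPb$, so (4) follows from Lemma~\ref{top}.
\end{proof}

Passing to the double branched covers, we obtain a statement about involutions. Hughes, Kim and Miller \cite{HKM} showed that Miyazawa's surfaces give exotic involutions of the standard $\CP$. Equivariant connected sums with complex conjugation then give involutions of $\#h\CP$. Ours do not arise in this way.

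\begin{thm}
For each $h\ge2$, the standard $\#h\CP$ has infinitely many smooth involutions with the following properties. They are topologically conjugate to the connected sum of $h$ complex conjugations, and no two are smoothly conjugate. None of them is an equivariant connected sum, at a fixed point, of complex conjugation on $\CP$ with another involution.
\end{thm}

\begin{proof}
Take the covering involutions of the surfaces $F_{h,d}$, and reverse the orientation. By Theorem~\ref{main}(4) they act on $\#h\CP$. A homeomorphism of pairs $(S^4,F_{h,d})\to(S^4,U_h)$ lifts to a topological conjugacy. The function $q$ depends only on the smooth orbifold, so Proposition~\ref{values} shows that no two of the involutions are smoothly conjugate. An equivariant summand given by complex conjugation would descend to a summand $P$ of $F_{h,d}$, contrary to Theorem~\ref{main}(2).
\end{proof}

\end{document}
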